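\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\title[Limit laws for planar $W_1$ distances]{Exact Variance Asymptotics and Limit Laws\\ for Empirical $W_1$ Distances in Two Dimensions}
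\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mu_n$ be the empirical measure of $n$ independent points whose law $\mu$ has a positive Lipschitz density $\rho$ on the unit square. We determine the fluctuations of $W_1(\mu_n,\mu)$ and of the length of the optimal matching between two such samples. The variance of $W_1(\mu_n,\mu)$ is asymptotic to an explicit multiple of $1/(n\log n)$, one logarithm below the concentration bound. The limit law is a weighted sum of centered chi-squared variables, governed by the operator $-\dv(\sqrt\rho\,\nabla)$. Both facts follow from a linearization theorem: the Kantorovich potential, multiplied by $\sqrt{\log n}$, asymptotically solves a linear elliptic equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The open problem and its source}
How much does the cost of an optimal matching vary from one random sample to the next? For $n$ uniform points in $Q=[0,1]^2$, Ajtai, Koml\'os and Tusn\'ady~\cite{AKT} showed that $W_1(\mu_n,\mu)$ has order $\sqrt{\log n/n}$. The leading constant was found only recently. Armegioiu, Goldman, Grotto and Trevisan~\cite{AGGT} obtained it on the torus. On the square, Huang, Wang, Wu and Meng~\cite[Theorem~1.1]{HWWM} proved that
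\begin{equation}\label{eq:first}
\sqrt{\frac n{\log n}}\;W_1(\mu_n,\mu)\longrightarrow\frac{\kappa_1}{2\sqrt\pi}
\end{equation}
in mean and almost surely. Here $\kappa_1$ is the variational constant of~\cite{AGGT}, whose reported value is about $0.8523$.

Fluctuation distributions and confidence thresholds are among the questions left open in~\cite[Section~1.3]{HWWM}. Bounded differences give $\Var W_1(\mu_n,\mu)=O(1/n)$, and to our knowledge the true order of the variance has not been identified. We find the order, the constant and the limit law.

Let $\mu=\rho\,dx$ be a probability measure on $Q$ with $\rho$ Lipschitz and $\min\rho>0$. Let $X_i,X_i'$ be independent with law $\mu$, and let $\mu_n,\mu_n'$ be the two empirical measures. We treat the one-sample and two-sample problems together by putting
\begin{equation}\label{eq:Z}
Z_n=\sqrt n\,(\mu_n-\mu)\quad\text{or}\quad Z_n=\sqrt{n/2}\,(\mu_n-\mu_n'),
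\qquad
\cS(f)=\sup_{\Lip v\le1}\langle f,v\rangle .
\end{equation}
By Kantorovich--Rubinstein duality, $\cS(Z_n)$ equals $\sqrt n\,W_1(\mu_n,\mu)$ or $\sqrt{n/2}\,W_1(\mu_n,\mu_n')$.

\subsection{Main result}
Let $\cL=-\dv(\sqrt\rho\,\nabla)$ on $Q$, with Neumann boundary conditions. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the nonzero eigenvalues of
\[
\cL\varphi_k=\lambda_k\,\rho\,\varphi_k,
\]
with the $\varphi_k$ orthonormal in $L^2(\mu)$. The min-max principle gives $\lambda_k\asymp k$. Let $g_1,g_2,\ldots$ be independent standard Gaussian variables.

\begin{theorem}\label{thm:main}
For either choice of $Z_n$,
\begin{align}
\sqrt{\log n}\,\bigl(\cS(Z_n)-\E\cS(Z_n)\bigr)&\ \xrightarrow{\ \mathrm{law}\ }\ \sqrt\pi\,\kappa_1\sum_{k\ge1}\frac{g_k^2-1}{\lambda_k},\label{eq:law}\\
\log n\;\Var\cS(Z_n)&\ \longrightarrow\ 2\pi\kappa_1^2\sum_{k\ge1}\lambda_k^{-2}.\label{eq:var}
\end{align}
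\end{theorem}

The limit has a positive third cumulant, so it is not Gaussian. For uniform points the eigenvalues are $\pi^2|k|^2$ with $k\in\mathbb N_0^2\setminus\{0\}$. Then $\sum\lambda_k^{-2}=\mathrm G/(6\pi^2)+1/90$, where $\mathrm G$ is Catalan's constant. In the original matching problem of~\cite{AKT} we therefore have
\[
\Var\Bigl(\min_{\tau\in S_n}\sum_{i=1}^n|X_i-X'_{\tau(i)}|\Bigr)
\sim\kappa_1^2\Bigl(\frac{2\mathrm G}{3\pi}+\frac{2\pi}{45}\Bigr)\frac n{\log n}.
\]

Theorem~\ref{thm:main} comes from a description of the optimizer. Write $\cL^{-1}Z_n=\sum_k\lambda_k^{-1}\langle Z_n,\varphi_k\rangle\varphi_k$.

\begin{theorem}\label{thm:potential}
Let $u_n$ be any measurable choice of maximizer in $\cS(Z_n)$, normalized by $\int u_n\,d\mu=0$. There is $C=C(\rho)$ such that, for $n\ge2$,
\[
\E\bigl\|\sqrt{\log n}\;u_n-2\sqrt\pi\,\kappa_1\,\cL^{-1}Z_n\bigr\|_{L^2(\mu)}^2\le C(\log n)^{-1/200}.
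\]
\end{theorem}

\begin{corollary}\label{cor:test}
Let $\theta$ be bounded with $\int\theta\,d\mu=0$, and put $\theta_k=\int\theta\varphi_k\,d\mu$. Let $\nu_n$ be the empirical measure of $n$ independent points with law $(1+\theta/\sqrt n)\mu$. Then
\[
\sqrt{n\log n}\,\bigl(W_1(\nu_n,\mu)-\E W_1(\mu_n,\mu)\bigr)\ \xrightarrow{\ \mathrm{law}\ }\ \sqrt\pi\,\kappa_1\sum_{k\ge1}\frac{(g_k+\theta_k)^2-1}{\lambda_k}.
\]
\end{corollary}

\subsection{Main contributions}
The cost $|x-y|$ is neither smooth nor strictly convex, so there is no linear equation around which to expand the transport problem. Theorem~\ref{thm:potential} shows that the small scales of the sample create one. At the macroscopic scale, mass moves as current does in a conductor with conductivity proportional to $\sqrt{\rho\log n}$. This explains both the extra logarithm in the variance and the square root in $\cL$.

Theorem~\ref{thm:main} gives the null distribution of the planar $W_1$ goodness-of-fit statistic. By Corollary~\ref{cor:test}, the test detects perturbations of size $n^{-1/2}$, although the statistic itself has the larger size $\sqrt{\log n/n}$. All our limits are centered at the exact mean. We do not expand that mean to the precision of the fluctuations.

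\subsection{Relation to prior results}
Limit laws for $W_1(\mu_n,\mu)$ are known on the line~\cite{BGM} and when the dual test class is Donsker~\cite{HKMS}. That condition fails in the plane. The central limit theorem of del Barrio and Loubes~\cite{BL}, for quadratic cost, is degenerate when the two laws coincide. We use their idea of linearizing the cost through the Efron--Stein inequality.

The closest fluctuation results concern the quadratic cost, for which the linearization of~\cite{CLPS,AST} is available. They are those of Feng and Mordant~\cite{FM} and Feng~\cite{Feng} for the cost on flat tori, and of Goldman and Huesmann~\cite{GH} for the displacement.

Treating the scales as the time of a controlled martingale is the idea behind the constant of~\cite{AGGT}. The profile in Section~\ref{sec:profile} solves the self-similar form of the corresponding Bellman equation, a singular Monge--Amp\`ere equation of the kind studied in~\cite{CY}. We claim no novelty for this profile or for first-order asymptotics. Section~\ref{sec:exact} uses three familiar tools: Minty's monotonicity argument~\cite{Minty}, the div--curl argument of Murat and Tartar~\cite{Murat}, and a pigeonhole choice of scales in the spirit of quantitative homogenization~\cite{AS}. The only matching theorem that we use is \eqref{eq:first}, and it serves only to identify our constant with $\kappa_1$.

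\subsection{Proof strategy and organization}
Put $m=\log n/(4\pi)$. The cost $\cS(Z_n)$ has size $\sqrt m$, and we must resolve changes of size $m^{-1/2}$. Let $u$ be an optimal potential, $J$ an optimal flux and $V$ the Coulomb field of the sample. The aim is to prove that $J=\sigma\nabla u$ on large scales, with $\sigma$ close to $\sqrt{\rho m}/\kappa_1$.

We first construct fluxes and potentials whose duality gap is $m^{-1/2}$ times a power of $\log m$. This narrowly misses the required precision. It does show that $J-V$ and $\sigma\nabla u-V$ have polylogarithmic size in total over about $m^{1/5}$ scales. Both errors are therefore almost constant over some long range of scales. Over that range $V$ performs a random walk, which moves much farther than the size of the errors. Monotonicity then forces $\sigma\nabla u-J$ to be a deterministic odd function of $V$, and such a function averages to zero in space.

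Section~\ref{sec:setup} fixes conventions and Section~\ref{sec:profile} studies the effective energy. Section~\ref{sec:construction} contains the construction. Section~\ref{sec:apriori} deduces the polylogarithmic bound and Section~\ref{sec:exact} removes the remaining error. Section~\ref{sec:final} proves the theorems. Section~\ref{sec:details} collects three routine technical points.

\subsection{AI use statement}
This paper was produced by an AI system. Its proofs have not been checked in a proof assistant.

\section{Problem setting and conventions}\label{sec:setup}

Throughout, $n$ is large, and $c,C$ are positive constants that depend only on $\rho$. Put
\begin{equation}\label{eq:scales}
m=\frac{\log n}{4\pi},\quad b=\bigl\lceil e^{(\log m)^2}\bigr\rceil,\quad \ell_j=b^{-j},\quad s=\frac{\log b}{2\pi},\quad \Lambda=s^2,\quad K=\lfloor m^{1/5}\rfloor .
\end{equation}
Let $N$ be the largest integer with $n\ell_N^2\ge b^2$. Then $Ns=m+O(s)$.

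The symbol $\sL$ denotes a quantity $(\log m)^C$, which may change from line to line. A quantity is \emph{negligible} if it is $O(m^{-r})$ for every $r$, uniformly in all other parameters. An example is $m^Cb^{-c}$. We write $\approx$ for equality up to a negligible error. An event is \emph{overwhelming} if its complement has negligible probability.

Let $\cD_j$ be the partition of $Q$ into squares of side $\ell_j$, called cells, and let $\sA_j$ be averaging over these cells. Put $G(x)=-(2\pi)^{-1}\log|x|$. We apply $\cS$ to any linear functional on Lipschitz functions that annihilates constants.

We use the inequalities of Bernstein, McDiarmid and Efron--Stein~\cite{BLM}. The first applies to a sum of independent centered variables, or a compensated Poisson integral, with variance at most $v$ and jumps at most $a$. It bounds the probability of a deviation $t$ by $2\exp(-c\min\{t^2/v,t/a\})$. We also use a crude transport bound. If $y_1,\ldots,y_r$ are independent with law $\nu$ on a square of side $\ell$, then
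\begin{equation}\label{eq:crude}
\Bigl\|\cS\Bigl(\sum_{i\le r}(\delta_{y_i}-\nu)\Bigr)\Bigr\|_{L^2(\PP)}\le C\ell\sqrt r\log(2+r).
\end{equation}
To see this, telescope over dyadic partitions down to side $\ell/\sqrt r$. Each level contributes at most $C\ell\sqrt r$.

We now pass to a Poisson process with the piecewise constant density $\bar\rho=\sA_1\rho$. Section~\ref{sec:flatten} constructs a homeomorphism $T$ of $Q$ with
\begin{equation}\label{eq:T}
T_\#\mu=\bar\rho\,dx,\qquad \|T-\mathrm{id}\|_\infty+\Lip(T-\mathrm{id})\le C/b .
\end{equation}
Let $\Pi$ be the counting measure of the points $T(X_i)$ up to an independent Poisson index of mean $n$. Define $\Pi'$ likewise and independently. According to the choice in \eqref{eq:Z}, put
\[
\xi=\frac{\Pi-n\bar\rho}{\sqrt n}\quad\text{or}\quad\xi=\frac{\Pi-\Pi'}{\sqrt{2n}},\qquad\text{and}\qquad \xi^0=\xi-\xi(Q)\bar\rho .
\]
In both cases $\xi$ is independent on disjoint sets and $\Var\langle\xi,f\rangle=\int f^2\bar\rho$. By \eqref{eq:crude},
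\begin{equation}\label{eq:poisson}
\E\cS(\xi^0-T_\#Z_n)\le Cn^{-1/4}\log n,\qquad \E\cS(Z_n)^2+\E\cS(\xi^0)^2\le Cm^2 .
\end{equation}

Put $u=(1-C/b)\,u_n\circ T^{-1}$, with $C$ chosen so that $\Lip u\le1$. By \eqref{eq:T}, \eqref{eq:poisson} and Markov's inequality,
\begin{equation}\label{eq:u}
\langle\xi^0,u\rangle\ge\cS(\xi^0)-m^{-5}\quad\text{on an overwhelming event}.
\end{equation}
As explained in Section~\ref{sec:flux}, we can also choose $J\in L^1(Q;\R^2)$ with
\begin{equation}\label{eq:J}
\int_QJ\cdot\nabla v=\langle\xi^0,v\rangle\ \text{ for all Lipschitz }v,\qquad \|J\|_1\le\cS(\xi^0)+m^{-5}.
\end{equation}

Let $\cF_j$ be generated by the numbers of points of each process in the cells of $\cD_j$. For $j\ge1$, given $\cF_j$, the points are independent and uniform in their cells. Hence $\E[\xi\mid\cF_j]=\sA_j\xi$. Put $\xi_j=(\sA_j-\sA_{j-1})\xi$. Let $\Omega_j$ be the event that, in every cell $\square$ of level at most $j$, each count is within $m\sqrt{n|\square|}$ of its mean. For $j\le N$ this is a relative error of at most $Cm/b$. Bernstein's inequality gives $\PP(\Omega_N^c)\le e^{-cm^2}$.

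\section{The effective energy and its Monge--Amp\`ere profile}\label{sec:profile}

We introduce two value functions. The first, $U(t,z)$, will be the cost per unit area when the mean flux is $z$ and the remaining scales have total variance $t$. The second, $H(t,p)$, will be the gain available to a $1$-Lipschitz potential with mean slope $p$. Both degenerate as the slope approaches the unit circle, so we estimate them in adapted coordinates.

\subsection{The profile}

\begin{lemma}\label{lem:profile}
There is a continuous radial function $h$ on the closed unit disc that vanishes on the circle, is smooth and positive inside, and satisfies
\[
D^2h<0,\qquad \det D^2h=h^{-2}.
\]
With $r=|p|$, $d=1-r$ and $w=-h'(r)$, we have
\begin{equation}\label{eq:asymp}
h\asymp d^{3/4},\qquad w\asymp r\,d^{-1/4},\qquad w'\asymp d^{-5/4},\qquad |h^{(i)}|\le C_id^{3/4-i}.
\end{equation}
\end{lemma}

\begin{proof}
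The radial equation is $ww'=r/h^2$. We first seek a solution $h=\chi(r^2)$ with $\chi(0)=1$. The equation becomes
\[
\chi'(v)=-\frac12\Bigl(\int_0^1\chi(\theta v)^{-2}\,d\theta\Bigr)^{1/2}.
\]
Picard iteration gives a solution near zero, and differentiating the equation shows that it is smooth. It continues as long as $h>0$. Since $h\le1$, we have $w\ge r$, so $h$ vanishes at a finite $r_0$. The function $h(r_0r)/r_0$ solves the same equation and vanishes at $1$. We now call this function $h$.

The quantity $y=w^3h/r$ satisfies
\[
y'=\frac wh(3-y)-\frac yr .
\]
On $[1/2,1)$ we have $w/h\ge c$. Thus $y$ decreases when $y\ge3$ and increases when $y$ is small, so $y\asymp1$. This says that $-h'\asymp h^{-1/3}$, and integration gives $h^{4/3}\asymp d$. The other bounds follow from $w'=r/(wh^2)$ and its derivatives.
\end{proof}

Put $\kappa=h(0)$. We will see in Section~\ref{sec:final} that $\kappa=\kappa_1$. Define
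\[
H(t,p)=\sqrt t\,h(p),\qquad U(t,z)=\max_{|p|\le1}\bigl(p\cdot z+H(t,p)\bigr).
\]
Then $U(t,z)\ge|z|$, and $U$ increases with $t$. A \emph{state} is a triple $(t,p,z)$ with $t>0$, $|p|<1$ and $z=-\nabla H(t,p)$, or equivalently $p=\nabla U(t,z)$. It is determined by $(t,p)$, and also by $(t,z)$. To a state we attach
\[
\omega=h(p)/\sqrt t,\qquad M=\bigl(-h(p)D^2h(p)\bigr)^{1/2}.
\]
The matrix $M$ has determinant one. Its radial and tangential eigenvalues are $\gamma$ and $1/\gamma$, with $\gamma\asymp d^{-1/4}$. Legendre duality and \eqref{eq:asymp} give
\begin{gather}
\partial_tH=\partial_tU=\omega/2,\qquad D^2H=-\omega^{-1}M^2,\qquad D^2U=\omega M^{-2},\label{eq:hjb}\\
h(p)\asymp\|M\|^{-3},\qquad |z|\asymp|p|\sqrt t\,\|M\|,\qquad \|D^2U\|\le Ct^{-1/2}.\label{eq:sizes}
\end{gather}
Since $D^2h(0)=-I/\kappa$ and $U$ is even, for $|z|\le\sqrt t$ we have
\begin{equation}\label{eq:origin}
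U(t,z)=\kappa\sqrt t+O(|z|^2t^{-1/2}),\qquad \nabla U(t,z)=\kappa z\,t^{-1/2}+O(|z|^3t^{-3/2}).
\end{equation}

\subsection{Adapted coordinates}
At a given state, put $B=M$ when working with $U$, and $B=\omega M^{-1}$ when working with $H$. Define
\[
\widetilde U(\tau,\eta)=\omega^{-1}\bigl[U(t+\tau,z+B\eta)-p\cdot(z+B\eta)\bigr],\qquad
\widetilde H(\tau,\eta)=\omega^{-1}H(t+\tau,p+B\eta).
\]
By \eqref{eq:hjb}, at the origin both have $\tau$-derivative $1/2$, while $D^2\widetilde U=I$ and $D^2\widetilde H=-I$.

\begin{lemma}\label{lem:coords}
There is $c>0$ such that the following holds at every state, for $|\tau|\le ct$ and $|\eta|\le c\sqrt t$. The point $p+\omega M^{-1}\eta$ lies in the open unit disc, and
\begin{equation}\label{eq:derivs}
|\partial_\tau^iD^j\widetilde U|+|\partial_\tau^iD^j\widetilde H|\le Ct^{1-i-j/2}\qquad(i+j\le4).
\end{equation}
If primes refer to the state at which $U$, respectively $H$, is evaluated, then $\omega'/\omega\in[1/2,2]$ and $\|B^{-1}B'\|,\|B'^{-1}B\|\le2$.
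\end{lemma}

\begin{proof}
We have $\widetilde H(\tau,\eta)=t\sqrt{1+\tau/t}\;\tilde h(\eta/\sqrt t)$, where $\tilde h(y)=h(p+h(p)M^{-1}y)/h(p)$. We claim that each derivative of $\tilde h$ is bounded on a fixed ball, uniformly in $p$. For $|p|\le3/4$ this follows from compactness. Otherwise, note that $h(p)M^{-1}$ has radial eigenvalue of order $d$ and tangential eigenvalue of order $\sqrt d$. The function $y\mapsto(1-|p+h(p)M^{-1}y|)/d$ therefore equals one at zero and has bounded derivatives on a fixed ball. The chain rule and \eqref{eq:asymp} prove the claim.

Next,
\[
\widetilde U(\tau,\eta)=\max_{\eta'}\bigl[\eta'\cdot(\eta-\nabla\widetilde H(0,0))+\widetilde H(\tau,\eta')\bigr].
\]
At $(\tau,\eta)=0$ the concave expression in brackets is maximal at $\eta'=0$, with Hessian $-I$. The implicit function theorem, in the variables $\tau/t$, $\eta/\sqrt t$ and $\eta'/\sqrt t$, gives \eqref{eq:derivs} for $\widetilde U$.

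For small $c$, the $\tau$-derivatives and the Hessians stay close to their values at the origin. By \eqref{eq:hjb}, this says that $\omega'/\omega$ is close to one and $B'^{-1}B$ is close to an orthogonal matrix.
\end{proof}

The flux near an atom is unbounded, so Lemma~\ref{lem:coords} does not apply to it. The next lemma shows that such a flux is cheap if it points along the background flux.

\begin{lemma}\label{lem:cone}
At a given state, choose axes with $p=|p|e_1$, and put $\mathcal C=\{\eta:|\eta_2|\le\eta_1\}$. If $z'=z+M(\eta+\eta')$ with $|\eta|\le c\sqrt t$ and $\eta'\in\mathcal C$, then
\[
|z'|\le p\cdot z'+h(p)\bigl((1-c)\sqrt t+C|\eta|+C|\eta'|\bigr).
\]
\end{lemma}

\begin{proof}
The function $\Psi(y)=|y|-p\cdot y$ is subadditive and $2$-Lipschitz. We have $\Psi(z)=\sqrt t\,wd$, and
\[
h-wd=\int_r^1(1-v)w'(v)\,dv\asymp h .
\]
Hence $\Psi(z)\le(1-c)\sqrt t\,h$. This settles the case $|p|\le1/2$, in which $h\asymp\|M\|\asymp1$.

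Let $|p|>1/2$. For $y_1>0$,
\[
\Psi(My)\le d\gamma y_1+\frac{y_2^2}{2\gamma^3y_1},\qquad d\gamma\asymp\gamma^{-3}\asymp h .
\]
Thus $\Psi(M\eta')\le Ch|\eta'|$. Also $M^{-1}z=\zeta e_1$ with $\zeta\asymp\sqrt t$ and $d\gamma\zeta=\Psi(z)$. So $\Psi(z+M\eta)\le\Psi(z)+Ch|\eta|$. Add the two bounds.
\end{proof}

\section{Nearly optimal fluxes and potentials}\label{sec:construction}

We treat the increments $\xi_j$ one at a time, each by a linear equation with constant coefficients. The coefficients are frozen on cells of $\cD_{j-2}$, which are much larger than the scales present in $\xi_j$. Boundary effects are then negligible, and no range of scales has to be left out.

\subsection{One level}
In this subsection $\square\in\cD_{j-2}$ with $j\ge3$, and $M$ is a fixed positive symmetric matrix with $\det M=1$ and $\|M\|\le m^{10}$. We write $\E'=\E[\,\cdot\mid\cF_{j-1}]$. All statements about $\E'$ are made on $\Omega_{j-1}$.

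\begin{lemma}\label{lem:level}
Let $j\le N$. There is an $\cF_j$-measurable $\psi\in C^1_c(\square)$ such that $\eta=M\nabla\psi$ has the following properties.
\begin{enumerate}
\item[(i)] Always $|\eta|\le\Lambda$, and $\eta$ has negligible oscillation on each cell of $\cD_{j+1}$.
\item[(ii)] For $x\in\square$ we have $\E'\eta(x)\approx0$, $\E'\eta(x)^{\otimes2}\approx\Sigma(x)$ and $\E'\eta(x)^{\otimes3}\approx0$. Here $\Sigma$ is deterministic and $\fint_\square\tr\Sigma\approx\bar\rho s$.
\item[(iii)] $|\square|^{-1}\E'\langle\xi,\psi\rangle\approx\bar\rho s$ and $|\square|^{-1}\E'\cS\bigl(\xi_j\one_\square+\dv(M\eta)\bigr)\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_M=G\circ M^{-1}$ and $\phi=G_M*(\xi_j\one_\square)$, so that $-\dv(M^2\nabla\phi)=\xi_j\one_\square$ in $\R^2$. Extend the grids to the plane. Put $k=M\nabla G_M$ and $k_x=(\sA_j-\sA_{j-1})[k(x-\cdot)]$. Then $M\nabla\phi(x)=\langle\xi,k_x\one_\square\rangle$.

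\emph{Kernel bounds.} Since $\det M=1$, the mean of $|M^{\pm1}e|^{-2}$ over unit vectors $e$ is one. Hence
\[
\int_{r<|y|<R}|k|^2=\frac1{2\pi}\log\frac Rr .
\]
The part of $k$ in $\{|y|<\ell_{j+1}\}$ has $L^1$ norm at most $m^C\ell_{j+1}$, so its $L^2$ norm after averaging is negligible. For $x$ in the concentric square $3\square$ we obtain
\begin{equation}\label{eq:kernel}
\int_\square|k_x|^2\le Cs,\qquad |k_x|\le\frac{m^C}{\ell_j},\qquad |k_x(y)|\le\frac{m^C\ell_{j-1}}{|x-y|^2}\ \text{ if }|x-y|\ge4\ell_{j-1}.
\end{equation}
The corresponding kernel of $\phi(x)$ is at most $m^C\min\{1,\ell_{j-1}/|x-y|\}$.

Given $\cF_{j-1}$, the vector $M\nabla\phi(x)$ is a sum of independent centered terms, one for each point. Their size $m^Cn^{-1/2}\ell_j^{-1}$ is negligible. Its third moments are therefore negligible, and its covariance is $\approx\bar\rho\int_\square k_x^{\otimes2}$.

\emph{The mean variance.} The function $x\mapsto\int_{\R^2}|k_x|^2$ is $\ell_{j-1}\mathbb Z^2$-periodic. Averaging $\sA_j$ over translations of the grid gives the Fourier multiplier $\varsigma(\ell_jq)$, where $\varsigma(q)=\prod_i\bigl(2\sin(q_i/2)/q_i\bigr)^2$. Also $|\hat k(q)|=|Mq|^{-1}$. Apply Plancherel's theorem with smooth cutoffs at low and high frequencies, and then remove the cutoffs. By Frullani's formula, the mean of $\int_{\R^2}|k_x|^2$ over a period is
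\begin{equation}\label{eq:frullani}
\frac1{4\pi^2}\int_{\R^2}\frac{\varsigma(\ell_jq)-\varsigma(\ell_{j-1}q)}{|Mq|^2}\,dq=\frac{\log b}{2\pi}=s .
\end{equation}

\emph{Truncation.} Call $\square$ good if
\[
|\xi_j|\le m/\ell_j,\qquad |M\nabla\phi|\le\Lambda/2,\qquad |\phi|\le m^{C}\ell_{j-1}\qquad\text{on }\square,
\]
for a suitable $C$. The gradient of the potential of a bounded density is log-Lipschitz. The first bound thus implies that $M\nabla\phi$ oscillates by at most $m^C/b$ on each cell of $\cD_{j+1}$. Bernstein's inequality at the $b^6$ centers of these cells shows that $\square$ is good with conditional probability at least $1-e^{-cs^3}$.

Let $\vartheta\in C_c^\infty(\square;[0,1])$ equal one at distance at least $\delta=\ell_{j-1}\sqrt b$ from $\partial\square$, with $|\nabla\vartheta|\le C/\delta$. Put $\psi=\vartheta\phi$ if $\square$ is good, and $\psi=0$ otherwise. On good cells $\phi M\nabla\vartheta$ is negligible, and (i) follows.

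The quantities in (ii) and (iii) have conditional second moments at most $b^C$; in $\langle\xi,\psi\rangle$ we first replace $\xi$ by $\E[\xi\mid\cF_j]$. By Cauchy--Schwarz we may therefore compute with $\vartheta\phi$ in place of $\psi$. This gives (ii) with $\Sigma(x)=\bar\rho\,\vartheta(x)^2\int_\square k_x^{\otimes2}$. Indeed, the layer of width $\delta$ around $\partial\square$ has relative area $O(b^{-1/2})$, and elsewhere in $\square$ we have $\int_{\square^c}|k_x|^2\le m^C/b$. So \eqref{eq:frullani} applies.

For the first part of (iii), the term $\sA_{j-1}\xi$ contributes nothing because $\E'\phi=0$. The other term is $\langle\xi_j,\vartheta\phi\rangle=\int M\nabla(\vartheta\phi)\cdot M\nabla\phi$, whose mean is computed as in (ii). For the second part, the functional
\[
\xi_j\one_\square+\dv\bigl(M^2\nabla(\vartheta\phi)\bigr)=-\dv\bigl(M^2\nabla((1-\vartheta)\phi)\bigr)
\]
is supported in $\overline\square$ and annihilates constants. A $1$-Lipschitz test can thus be replaced by a $C$-Lipschitz test supported in $3\square$. So its $\cS$-norm is at most $m^C\int_{3\square}|\nabla((1-\vartheta)\phi)|$. The integrand has conditional mean at most $m^C$ in the layer, and at most $m^Cb^{-1/2}$ elsewhere by \eqref{eq:kernel}.
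\end{proof}

\begin{lemma}\label{lem:last}
Let $j=N+1$, and let $\mathcal C$ be a closed cone of opening $\pi/2$. There are random integrable fields $\eta,\eta'$ supported in $\square$ with $|\eta|\le\Lambda$, $\eta'\in\mathcal C$, $\E'|\eta'|\le C$, $\E'(\eta+\eta')\approx0$ and
\[
|\square|^{-1}\E'\cS\bigl((\xi-\sA_N\xi)\one_\square+\dv(M(\eta+\eta'))\bigr)\approx0 .
\]
\end{lemma}

\begin{proof}
Fix a smooth probability density $\beta$ with compact support in the interior of $-\mathcal C$. Put
\[
k^{\rm c}(y)=-y\int_1^\infty\beta(ry)\,r\,dr,\qquad k^{\rm r}=\nabla G*\beta,\qquad k=k^{\rm c}+k^{\rm r}.
\]
The field $k^{\rm c}$ is integrable, compactly supported and $\mathcal C$-valued, and $-\dv k^{\rm c}=\delta_0-\beta$. So $-\dv k=\delta_0$. The rescaled kernel $k_n(x)=\sqrt n\,k(\sqrt nM^{-1}x)$ satisfies $-\dv(Mk_n)=\delta_0$, and so does $-k_n(-x)$.

The measure $(\xi-\sA_N\xi)\one_\square$ is a sum of terms $\alpha(\delta_y-\nu_y)$. Here $y$ is a point of one of the processes, $\nu_y$ is uniform on its cell of $\cD_N$, and $|\alpha|\le n^{-1/2}$. Convolve such a term with $k_n$ if $\alpha>0$ and with $-k_n(-\,\cdot)$ if $\alpha<0$. The resulting sum has conditional mean zero and consists of three parts.

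The part from $k^{\rm c}$ and the atoms is $\mathcal C$-valued, and its length has conditional mean at most $C$. The part from $k^{\rm c}$ and the measures $\nu_y$ is bounded by $C$. The part from $k^{\rm r}$ is a sum of independent centered terms bounded by $C$, with variance at most $C\log(\sqrt n\,\ell_{N-1}\|M\|)\le Cs$ on $3\square$.

Let $\eta'$ be the first part and $\eta$ the sum of the other two, both restricted to $\square$. Replace $\eta$ by zero where $|\eta|>\Lambda$. By Bernstein's inequality, this change has negligible conditional mean size at each point. The error caused by the restriction to $\square$ is estimated as in the last proof: outside $\square$, at distance more than $\ell_N\sqrt b$ from it, only the third part is present, and its variance is at most $m^C/b$.
\end{proof}

\subsection{All levels}
Put $\bar t(x)=\bar\rho(x)(N-K)s$ and $\E_K=\E[\,\cdot\mid\cF_K]$. Let $\Omega_*$ be the event that $\PP(\Omega_N^c\mid\cF_K)\le e^{-cm^2}$. For small $c$ it is overwhelming, and it is contained in $\Omega_K$ up to a null set.

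\begin{proposition}\label{prop:construction}
Let $Y$ be an $\cF_K$-measurable vector field with negligible oscillation on each cell of $\cD_{K+1}$. The following statements hold on $\Omega_*$.
\begin{enumerate}
\item[(a)] If $|Y|\le\sqrt m$, then
\[
\E_K\sup_{\Lip v\le1}\Bigl(\langle\xi-\sA_K\xi,v\rangle+\int_QY\cdot\nabla v\Bigr)\le\int_QU(\bar t,Y)+\frac{\sL}{\sqrt m}.
\]
\item[(b)] If $|Y|\le1/2$, there is a random Lipschitz function $v$ with $|Y+\nabla v|\le1$ and
\[
\E_K\langle\xi^0,v\rangle\ge\int_QH(\bar t,Y)-\frac{\sL}{\sqrt m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
All random quantities below are at most $n^C$, and $n^Ce^{-cm^2}$ is negligible. We may therefore use Lemmas~\ref{lem:level} and~\ref{lem:last} as if $\Omega_N$ always held.

\emph{Construction.} On each cell of $\cD_1$ define a clock by
\[
t_{N+1}=t_N=\Lambda^6,\qquad t_{j-1}-t_j=\tau_j:=\bar\rho s+\Lambda^5/t_j\quad(K<j\le N).
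\]
Since $t_j\ge\Lambda^6+(N-j)$, we have
\begin{equation}\label{eq:clock}
\sum_j\Lambda^5/t_j\le\sL,\qquad \sum_j\Lambda^5/t_j^2\le C,\qquad t_K=\bar t+O(\sL).
\end{equation}
We define fields $Y_j$, starting from $Y_K=Y$. They are fluxes in case (a) and slopes in case (b). For $j=K+1,K+2$, in case (a) we add to $Y_{j-1}$ the fields $\eta$ of Lemma~\ref{lem:level} with $M=I$. In case (b) we add nothing at these two steps.

Let $K+3\le j\le N$ and $\square\in\cD_{j-2}$. Let $Y_\square$ be the value of $Y_{j-3}$ at the center of $\square$. The pair $(t_j,Y_\square)$ determines a state, and hence $\omega$, $M$ and $B$. Call $\square$ \emph{stopped} if $\|M\|>m^{10}$ or if its parent was stopped at the previous step. Otherwise call it \emph{active}. Put
\[
Y_j=Y_{j-1}+B\eta\ \text{ on active cells},\qquad Y_j=Y_{j-1}\ \text{ on stopped cells},
\]
with $\eta$ from Lemma~\ref{lem:level}. In case (a) we make one more step, $j=N+1$, in the same way. Its increment is $M(\eta+\eta')$, from Lemma~\ref{lem:last} with the cone of Lemma~\ref{lem:cone}. In case (b) the increment is $\nabla(\omega\psi)$, and we let $v$ be the sum of all the functions $\omega\psi$.

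By Lemma~\ref{lem:level}(i), $Y_{j-3}\approx Y_\square$ on $\square$. On active cells $\|B^{\pm1}\|\le m^C$. Along a nested sequence of active cells, consecutive base points differ by a negligible error and by one earlier increment. By induction, this difference has size $O(\Lambda)$ in the adapted coordinates of the earlier state. Since $\Lambda\ll\sqrt{t_j}$, Lemma~\ref{lem:coords} shows that consecutive matrices $B$ are comparable within a factor two, which continues the induction. The induction starts because $\|M\|\le C$ during the first few steps. Thus, on an active cell,
\begin{equation}\label{eq:R}
Y_{j-1}=Y_\square+BR,\qquad |R|\le C\Lambda,\qquad \E[R\mid\cF_{j-3}]\approx0 .
\end{equation}
The last relation follows from Lemma~\ref{lem:level}(ii) at steps $j-2$ and $j-1$. In case (b), Lemma~\ref{lem:coords} also gives $|Y_j|<1$, so $|Y+\nabla v|\le1$.

On a cell first stopped at step $j$, the values $Y_{j-3},Y_{j-2},Y_{j-1}$ all lie within $O(\Lambda)$ of the state of its parent, in adapted coordinates. By \eqref{eq:sizes}, on such a cell and for all $i\ge j-3$,
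\begin{equation}\label{eq:stopped}
|Y_i|\ge cm^{10}\ \text{ in case (a)},\qquad h(Y_i)\le Cm^{-30}\ \text{ in case (b)}.
\end{equation}

\emph{One step.} Let $F=U$ in case (a) and $F=H$ in case (b). Let $\square$ be active at step $j\le N$. Up to a term linear in $\eta$,
\[
F(t_j,Y_j)-F(t_{j-1},Y_{j-1})=\omega\bigl[\widetilde F(0,R+\eta)-\widetilde F(\tau_j,R)\bigr].
\]
Expand at the origin to order three, counting $\tau_j$ as second order. By \eqref{eq:derivs} the remainder is $O(\Lambda^4/t_j)$. The coefficients are $\cF_{j-3}$-measurable.

Condition first on $\cF_{j-1}$. By Lemma~\ref{lem:level}(ii), this removes the terms of degree one or three in $\eta$ and replaces $\eta^{\otimes2}$ by $\Sigma(x)$. Then condition on $\cF_{j-3}$. By \eqref{eq:R}, this removes the terms in $R\otimes\Sigma(x)$ and $\tau_jR$. What remains is $\pm\frac12\tr\Sigma(x)-\frac12\tau_j$. Averaging over $\square$ gives
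\begin{equation}\label{eq:step}
\E\Bigl[\fint_\square\bigl(F(t_j,Y_j)-F(t_{j-1},Y_{j-1})\bigr)\Bigm|\cF_{j-3}\Bigr]\approx\frac\omega2\Bigl(\pm\bar\rho s-\tau_j+O(\Lambda^4/t_j)\Bigr),
\end{equation}
with the sign $+$ for $U$ and $-$ for $H$.

\emph{Proof of (a).} By the choice of $\tau_j$, the right side of \eqref{eq:step} is negative. On stopped cells $U(t_j,Y_j)$ decreases with $j$. Each of the first two steps increases $\E_K\int U$ by at most $C\Lambda^2/\sqrt m$, by \eqref{eq:sizes}. On an active cell at step $N+1$, Lemmas~\ref{lem:cone} and~\ref{lem:last} and $\sqrt{t_N}\gg\Lambda$ give, up to a negligible error,
\[
\E[\,|Y_{N+1}|\mid\cF_N]\le p\cdot Y_N+H(t_N,p)\le U(t_N,Y_N).
\]
On stopped cells $|Y_{N+1}|\le U(t_N,Y_N)$ as well. With \eqref{eq:clock} we obtain
\begin{equation}\label{eq:primal}
\E_K\int_Q|Y_{N+1}|\le\int_QU(\bar t,Y)+\sL m^{-1/2}.
\end{equation}

The supremum in (a) is at most $\int|Y_{N+1}|$ plus two kinds of error. The divergence errors of Lemmas~\ref{lem:level}(iii) and~\ref{lem:last} have negligible total mean. On a cell first stopped at step $j$, the source $(\xi-\sA_{j-1}\xi)\one_\square$ has not been transported. By \eqref{eq:crude}, its conditional expected cost is at most $Cm|\square|$. By \eqref{eq:stopped} and \eqref{eq:primal}, the expected area of the stopped region is at most $Cm^{-9}$. This proves (a).

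\emph{Proof of (b).} Work on one cell of $\cD_1$. Let $y_j$ be the $\E_K$-mean of the spatial average of $H(t_j,Y_j)$. Let $r_j$ be the same mean for the coefficient $\omega$ used at step $j$, taken to be zero on stopped cells. For $j\ge K+3$, \eqref{eq:stopped} and \eqref{eq:step} give
\begin{equation}\label{eq:dual}
y_{j-1}-y_j=\bigl(\bar\rho s+O(\Lambda^5/t_j)\bigr)r_j+O(m^{-20}),\qquad r_j=\frac{y_{j-3}}{\sqrt{t_jt_{j-3}}}+O(m^{-20}).
\end{equation}
In the first two steps $y_j$ decreases by $O(s/\sqrt m)$. In particular $y_{j-3}\ge y_{j-1}-O(m^{-20})$. Inserting this in \eqref{eq:dual} yields
\[
\frac{y_j}{t_j}\le\Bigl(1+\frac{C\Lambda^5}{t_j^2}\Bigr)\frac{y_{j-1}}{t_{j-1}}+O(m^{-19}).
\]
By \eqref{eq:clock}, $y_j\le Ct_j/\sqrt m$ for all $j$. Hence $r_j\le C/\sqrt m$ and $y_N\le\sL/\sqrt m$. Summing the first relation in \eqref{eq:dual} now gives
\[
\sum_j\bar\rho s\,r_j\ge y_K-\sL m^{-1/2}.
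\]
By Lemma~\ref{lem:level}(iii), the left side is, up to a negligible error, the contribution per unit area to $\E_K\langle\xi,v\rangle$. Finally $\langle\xi^0,v\rangle\approx\langle\xi,v\rangle$, because $|\xi(Q)|\le Cm$ and $\|v\|_\infty\le m^C\ell_K$. Sum over the cells of $\cD_1$ and use \eqref{eq:clock}.
\end{proof}

\section{Linearization up to a polylogarithmic error}\label{sec:apriori}

We now compare the pair $(u,J)$ with perturbed versions of the construction. Put
\[
\sigma=\frac{\sqrt{\bar\rho\,m}}\kappa,\qquad V=\nabla G*\xi,\qquad A=J-V,\qquad A'=\sigma\nabla u-V .
\]

\begin{proposition}\label{prop:apriori}
We can write $\sA_{K-1}A=D_1+D_2$ so that
\begin{equation}\label{eq:apriori}
\E\|\sA_{K-1}A'\|_2^2\le\sL,\qquad \E\|D_1\|_2^2\le\sL,\qquad \E\|D_2\|_1\le\sL m^{-1/2}.
\end{equation}
Moreover, on an overwhelming event,
\begin{equation}\label{eq:rough}
\cS(\xi^0)=\kappa\sqrt m\int_Q\sqrt\rho+O(1),\qquad \sqrt m\,\Bigl\|u-\int_Qu\Bigr\|_4\le\sL .
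\end{equation}
\end{proposition}

\begin{proof}
\emph{The reference field.} Let $\phi_0$ be the mean-zero Neumann solution of $-\Delta\phi_0=\sA_K\xi^0$, and put $Y_0=\nabla\phi_0$. By the method of images, the Neumann Green function $G_Q$ has logarithmic singularities and satisfies
\begin{equation}\label{eq:images}
|\nabla_xG_Q(x,y)-\nabla G(x-y)|\le\frac C{|x-y|+\dist(x,\partial Q)} .
\end{equation}
On $\Omega_K$ we have $|\sA_K\xi^0|\le Cm/\ell_K$, so $Y_0$ has negligible oscillation on the cells of $\cD_{K+1}$. The Poisson integrals $\phi_0(x)$ and $Y_0(x)$ have variances $O(1)$ and $O(Ks)$ and negligible jumps. There are $e^{O(Ks)}$ cells in $\cD_{K+1}$. Bernstein's inequality therefore gives, on an overwhelming event,
\begin{equation}\label{eq:ref}
\|Y_0\|_\infty\le m^{1/4},\qquad \|\phi_0\|_4\le\sL .
\end{equation}
For the second bound, note that $\{|\phi_0|>s\}$ has negligible expected area, while $\|\phi_0\|_\infty\le Cm^{1/4}$. We work on this event and on $\Omega_*$.

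Put $p_0=\nabla U(\bar t,Y_0)$ and $I_0=\int_QU(\bar t,Y_0)$. Since $\bar t=\bar\rho m+O(m^{1/4})$, \eqref{eq:origin} gives
\[
p_0=Y_0/\sigma+O(m^{-3/4}),\qquad I_0=\kappa\sqrt m\int_Q\sqrt\rho+O(1).
\]
Define $\hat\sigma$ like $\sigma$, with $\bar\rho$ replaced by a mollification of $\rho$ at scale $\ell_1$. Then $P_0=\nabla(\phi_0/\hat\sigma)$ has negligible oscillation on the cells of $\cD_{K+1}$, and
\begin{equation}\label{eq:P0}
|P_0-p_0|\le C(1+|\phi_0|)\,m^{-1/2}.
\end{equation}

\emph{Two perturbed problems.} Let $q$ be a vector field that is constant on the cells of $\cD_{K-1}$, with values in $m^{-3}\mathbb Z^2$ and $|q|\le\sqrt m/4$. Define
\[
F^+(q)=\sup_{\Lip v\le1}\Bigl(\langle\xi^0,v\rangle+\int q\cdot\nabla v\Bigr),\qquad
F^-(q)=\sup\bigl\{\langle\xi^0,v\rangle:|\nabla v+q/\sqrt m|\le1\bigr\}.
\]
Taylor's formula gives, for all $z$ and for $|p|\le1/2$,
\begin{align*}
U(\bar t,Y_0+z)&\le U(\bar t,Y_0)+p_0\cdot z+Cm^{-1/2}|z|^2,\\
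H(\bar t,p)&\ge U(\bar t,Y_0)-Y_0\cdot p-C\sqrt m\,|p-p_0|^2 .
\end{align*}
Apply Proposition~\ref{prop:construction}(a) with $Y=Y_0+q$. Apply part (b) with $Y=P_0+q/\sqrt m$, and test $F^-(q)$ with $\phi_0/\hat\sigma+v$. Since $\E_K\langle\xi^0,\phi_0/\hat\sigma\rangle=\int Y_0\cdot P_0$, we obtain
\begin{equation}\label{eq:pm}
\begin{aligned}
\E_KF^+(q)&\le I_0+\int q\cdot Y_0/\sigma+m^{-1/2}\bigl(C\|q\|_2^2+\sL\bigr),\\
\E_KF^-(q)&\ge I_0-m^{-1/2}\int q\cdot Y_0-m^{-1/2}\bigl(C\|q\|_2^2+\sL\bigr).
\end{aligned}
\end{equation}

Moving one point within its cell of $\cD_K$ changes $F^\pm(q)$ by at most $C\ell_Kn^{-1/2}$. By McDiarmid's inequality, a deviation of $1/m$ from the conditional mean has conditional probability at most $2\exp(-cm^{-2}\ell_K^{-2})$. The number of fields $q$ is at most $\exp(Cb^{-2}\ell_K^{-2}\log m)$. Hence, on an overwhelming event, \eqref{eq:pm} holds without $\E_K$ for all $q$ at once. Taking $q=0$ gives $\cS(\xi^0)=I_0+O(\sL m^{-1/2})$, and so the first part of \eqref{eq:rough}.

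\emph{Stability.} By \eqref{eq:u} and \eqref{eq:J},
\[
F^+(q)\ge\cS(\xi^0)-m^{-5}+\int q\cdot\nabla u,\qquad
F^-(q)\le\cS(\xi^0)+m^{-5}-m^{-1/2}\int q\cdot J .
\]
Let $D$ be either $\sqrt m\,\sA_{K-1}(\nabla u-Y_0/\sigma)$ or $\sA_{K-1}(J-Y_0)$. We have shown that $\int q\cdot D\le C\|q\|_2^2+\sL$ for all $q$. Choose for $q$ a rounding of $cD\min\{1,\sqrt m/|D|\}$, with $c$ small. The rounding is harmless because $\|D\|_1\le C\sqrt m$. We find
\begin{equation}\label{eq:huber}
\int_Q\min\bigl\{|D|^2,\sqrt m\,|D|\bigr\}\le\sL .
\end{equation}
For the first choice of $D$ we have $|D|\le C\sqrt m$, so $\|D\|_2^2\le\sL$. For the second we split $D$ according to whether $|D|\le\sqrt m$. The exceptional event contributes negligibly to the expectations, by \eqref{eq:poisson} and Cauchy--Schwarz; on it we assign the whole flux error to $D_2$.

This proves \eqref{eq:apriori} with $Y_0$ in place of $V$. It remains to see that $\E\|\sA_{K-1}(Y_0-V)\|_2^2\le C$. By \eqref{eq:images}, the variance of $Y_0-\nabla G*\sA_K\xi$ at $x$ is at most $C\log(2/\dist(x,\partial Q))$, which is integrable. The variance of $\sA_{K-1}\nabla G*(\xi-\sA_K\xi)$ is $O(b^{-2})$. This follows from Poincar\'e's inequality on the cells of $\cD_K$, since $\|D^2G*\one_\square\|_2=|\square|^{1/2}$.

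Finally, $v=\sqrt m(u-\phi_0/\hat\sigma)$ is $C\sqrt m$-Lipschitz, and $\|\sA_{K-1}\nabla v\|_2\le\sL$ by \eqref{eq:P0} and \eqref{eq:huber}. Reflect $v$ evenly and mollify at scale $1/m$. This changes $v$ by $O(m^{-1/2})$. The gradient of the result differs negligibly from the mollification of $\sA_{K-1}\nabla v$. Sobolev's inequality and \eqref{eq:ref} give the second part of \eqref{eq:rough}.
\end{proof}

\section{Monotonicity and the exact linear law}\label{sec:exact}

The bounds \eqref{eq:apriori} still allow the error to sit at the macroscopic scale, where it would change the limit law. We now exclude this.

\begin{proposition}\label{prop:ohm}
We have $\E\|\sA_1(\sigma\nabla u-J)\|_1\le\sL m^{-1/100}$.
\end{proposition}

\subsection{A range of scales on which the errors are constant}
The interval $[K/2,K-1]$ contains at least $cm^{1/10}$ disjoint intervals $[k_0,k+1]$ with integer ends and $k-k_0=\lfloor m^{1/10}\rfloor$. The corresponding projections $\sA_{k+1}-\sA_{k_0}$ are mutually orthogonal in $L^2$ and have norm at most two in $L^1$. By \eqref{eq:apriori}, there is a deterministic choice of interval for which
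\begin{equation}\label{eq:window}
\E\|(\sA_{k+1}-\sA_{k_0})A'\|_2^2\le\sL m^{-1/10},\qquad
\E\|(\sA_{k+1}-\sA_{k_0})A\|_1\le\sL m^{-1/20}.
\end{equation}
We fix it, and put $\eps=m^{-1/50}$.

\subsection{Averaging over the Coulomb field}
Let $B(x,r)$ be the disc with center $x$ and radius $r$. The field at $x$ generated outside it is
\[
V_r(x)=\int_{Q\setminus B(x,r)}\nabla G(x-y)\,\xi(dy).
\]

\begin{lemma}\label{lem:average}
Let $\ell_K\le r<R$. For each center $x$ of a cell of $\cD_k$, let $f_x$ be a random function on $\R^2$ that is determined by the restriction of $\xi$ to $B(x,r)$. Assume that $|f_x|\le a\le m^C$ and $\Lip f_x\le m^C$. Put
\[
\bar f_x(w)=\E f_x\bigl(w+V_r(x)-V_R(x)\bigr).
\]
\begin{enumerate}
\item[(i)] If $R=\ell_{j+1}$ with $j+1\le k$, the average of $f_x(V_r(x))-\bar f_x(V_R(x))$ over the centers in any cell of $\cD_j$ has negligible second moment.
\item[(ii)] If $B(x,R)$ lies in a cell of $\cD_1$, then, up to a negligible error,
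\[
|\bar f_x(w)-\bar f_x(w')|\le\frac{Ca\,|w-w'|}{\sqrt{\log(R/r)}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|x-y|\ge4R$. Remove from $V_r(x)$ and $V_R(x)$ the contribution of $B(y,R)$, and do the same with $x$ and $y$ exchanged. Each removed term has $L^2(\PP)$ norm at most $CR/|x-y|$. Given $\xi$ outside the two discs, the two modified differences are independent and centered. The original differences thus have product mean at most $m^CR/|x-y|$ in absolute value. Averaging over $x,y$ in a square of side $bR$ gives $m^C/b$, which proves (i).

For (ii), the vector $V_r(x)-V_R(x)$ is independent of $f_x$. It is a compensated Poisson integral with covariance $(4\pi)^{-1}\bar\rho\log(R/r)\,I$ and jumps at most $n^{-1/2}/\ell_K=n^{-1/2+o(1)}$. Mollify $f_x$ at scale $n^{-1/10}$ and use Lindeberg's replacement. This replaces the vector by a Gaussian one with a negligible error. A shift by $w-w'$ changes the Gaussian law by at most $C|w-w'|/\sqrt{\log(R/r)}$ in total variation.
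\end{proof}

\subsection{A local monotone relation}
From now on $r=\ell_{k-1}$ and $R=\ell_{k_0+1}$. Call $\square\in\cD_k$ \emph{interior} if its center $x$ is at distance more than $\ell_2$ from the grid lines of $\cD_1$. The other cells have negligible total area. For an interior cell put $V_\square=\nabla G*(\xi\one_{B(x,r)})$.

Let $\Gamma_\square$ be the set of $(z,p)\in\R^2\times\R^2$ for which there are $J'\in L^1(\square;\R^2)$ and a $1$-Lipschitz $u'$ on $\square$ with
\begin{gather}
-\dv J'=\xi\ \text{ in the interior of }\square,\qquad \fint_\square|J'|\le m^2,\qquad \fint_\square\bigl(|J'|-J'\cdot\nabla u'\bigr)\le m^{-2},\label{eq:G1}\\
\fint_\square\bigl|\sA_{k+1}(J'-V_\square)-z\bigr|\le\eps,\qquad
\fint_\square\bigl|\sA_{k+1}(\sigma\nabla u'-V_\square)-p\bigr|^2\le\eps^2 .\label{eq:G2}
\end{gather}
This set is determined by the restriction of $\xi$ to $B(x,r)$. Reflecting $\xi$ through $x$ preserves its law on $B(x,\ell_2)$ and replaces $\Gamma_\square$ by $-\Gamma_\square$.

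\begin{lemma}\label{lem:monotone}
If $(\delta z,\delta p)$ is the difference of two elements of $\Gamma_\square$, then
\[
\delta z\cdot\delta p\ge-\sL\eps\,\bigl(|\delta z|+|\delta p|+\eps\bigr).
\]
\end{lemma}

\begin{proof}
Let $\delta J$ and $\delta u$ be the differences of the corresponding fluxes and potentials. Rescale $\square$ to the unit square, keeping the values of fluxes and gradients fixed. The field $\delta J$ is divergence-free. Put $v(y)=\sigma\,\delta u(y)-\delta p\cdot y$. By \eqref{eq:G2},
\[
\|\sA_{k+1}\delta J-\delta z\|_1\le2\eps,\qquad \|\sA_{k+1}\nabla v\|_2\le2\eps .
\]
In particular $|\delta p|\le C\sqrt m$ and $\Lip v\le C\sqrt m$.

Let $\square'$ be the concentric square of side $1/2$, and let $\tilde v$ be the mollification of $v$ at scale $m^{-2}$. The cells of $\cD_{k+1}$ now have side $1/b$, so $\|\nabla\tilde v\|_{L^2(\square')}\le3\eps$. For $y\in\square'$,
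\[
\Bigl|\tilde v(y)-\fint_{\square'}\tilde v\Bigr|\le C\int_{\square'}\frac{|\nabla\tilde v(y')|}{|y-y'|}\,dy'\le C\eps\sqrt{\log m}+Cm^{-3/2}.
\]
Here we used Cauchy--Schwarz for $|y-y'|>m^{-2}$ and the Lipschitz bound otherwise. After adding a constant to $v$, we thus have $|v|\le\sL\eps$ on $\square'$.

Fix a smooth probability density $\chi$ supported in $\square'$. Both potentials are $1$-Lipschitz, so $\delta J\cdot\nabla\delta u$ is at least minus the sum of the two integrands $|J'|-J'\cdot\nabla u'$ in \eqref{eq:G1}. Integration by parts gives
\[
-Cm^{-3/2}\le\int\chi\,\delta J\cdot\sigma\nabla\delta u=\delta p\cdot\int\chi\,\delta J-\int v\,\nabla\chi\cdot\delta J .
\]
The functions $\chi$ and $v\nabla\chi$ are $C\sqrt m$-Lipschitz, and $\|\delta J\|_1\le2m^2$. So $\delta J$ can be replaced by $\sA_{k+1}\delta J$ on the right with a negligible error. The right side is then at most $\delta p\cdot\delta z+C\eps|\delta p|+\sL\eps(|\delta z|+\eps)$.
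\end{proof}

\subsection{Proof of Proposition~\ref{prop:ohm}}
Choose $\square\in\cD_k$ uniformly and independently of everything else, and let $x$ be its center. We write $\PP^*$ and $\E^*$ for the joint law and expectation.

\emph{Step 1: the true pair belongs to the relation.} Suppose that $\square$ is interior, and take
\begin{gather*}
J'(y)=J(y)-\tfrac12\xi(Q)\bar\rho\,(y-x),\qquad u'=u,\\
z=V_r(x)+\sA_{k_0}A(x),\qquad p=V_r(x)+\sA_{k_0}A'(x).
\end{gather*}
Then $-\dv J'=\xi$, and $J'-J$ is negligible in mean square. For $y\in\square$, the variance of $V(y)-V_\square(y)-V_r(x)$ is $O(b^{-2})$. Apply Markov's inequality, using \eqref{eq:poisson}--\eqref{eq:J} for \eqref{eq:G1} and \eqref{eq:window} for \eqref{eq:G2}. It shows that $(z,p)\in\Gamma_\square$ with $\PP^*$-probability at least $1-\eps$.

Let $\beta=(\beta_1,\beta_2)$ be a nearest point of $\eps\mathbb Z^4$ to $(\sA_{k_0}A(x),\sA_{k_0}A'(x))$. By \eqref{eq:apriori}, $\PP^*(|\beta|>\eps^{-1/2})\le\sL\eps$. Define
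\[
f_\square(z,p)=\min\Bigl\{1,\bigl(2-\eps^{-1}\dist((z,p),\Gamma_\square)\bigr)_+\Bigr\},
\]
with $f_\square=0$ if $\Gamma_\square$ is empty or $\square$ is not interior. We have proved that
\begin{equation}\label{eq:true}
\E^*\Bigl[f_\square\bigl(V_r(x)+\beta_1,V_r(x)+\beta_2\bigr)\one_{\{|\beta|\le\eps^{-1/2}\}}\Bigr]\ge1-\sL\eps .
\end{equation}

\emph{Step 2: passage to a deterministic relation.} For a fixed cell put $\Xi=V_r(x)-V_R(x)$ and
\[
\bar f_\square(z,p)=\E f_\square(z+\Xi,p+\Xi).
\]
The label $\beta$ may depend on the whole sample. However, it is constant on each cell of $\cD_{k_0}$, and only $m^C$ of its values count in \eqref{eq:true}. Apply Lemma~\ref{lem:average}(i) to each of these values and add the errors. We find that \eqref{eq:true} also holds with $f_\square$ and $V_r$ replaced by $\bar f_\square$ and $V_R$. Since $\bar f_\square\le1$, with $\PP^*$-probability at least $1-\sL\eps$ we have
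\[
|\beta|\le\eps^{-1/2},\qquad \bar f_\square\bigl(V_R(x)+\beta_1,V_R(x)+\beta_2\bigr)\ge7/8 .
\]
Now shift both arguments by $-(\beta_1+\beta_2)/2$. By Lemma~\ref{lem:average}(ii), this changes the value by at most $C\eps^{-1/2}m^{-1/20}=o(1)$. Put $\alpha_*=(\beta_2-\beta_1)/2$. With the same probability,
\begin{equation}\label{eq:shifted}
|\alpha_*|\le\eps^{-1/2},\qquad \bar f_\square\bigl(V_R(x)-\alpha_*,V_R(x)+\alpha_*\bigr)\ge3/4 .
\end{equation}

\emph{Step 3: the error is a function of the field.} Suppose that $\bar f_\square(w-\alpha,w+\alpha)>1/2$ and $\bar f_\square(w-\alpha',w+\alpha')>1/2$. Then, with positive probability, both
\[
(w+\Xi-\alpha,\;w+\Xi+\alpha)\quad\text{and}\quad(w+\Xi-\alpha',\;w+\Xi+\alpha')
\]
lie within $2\eps$ of $\Gamma_\square$. Lemma~\ref{lem:monotone} gives $|\alpha-\alpha'|^2\le\sL\eps(|\alpha-\alpha'|+\eps)$. Hence
\begin{equation}\label{eq:unique}
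|\alpha-\alpha'|\le\sL\eps .
\end{equation}
With sums over $\alpha\in\frac\eps2\mathbb Z^2$ such that $|\alpha|\le\eps^{-1/2}$, define
\[
\pi_\alpha(w)=\bigl(4\bar f_\square(w-\alpha,w+\alpha)-2\bigr)_+,\qquad
\Phi_\square(w)=\frac{\sum_\alpha\alpha\,\pi_\alpha(w)}{\max\{1,\sum_\alpha\pi_\alpha(w)\}} .
\]
The function $\Phi_\square$ is deterministic, bounded by $\eps^{-1/2}$ and $m^C$-Lipschitz. Reflection through $x$ shows that $\bar f_\square$ is even, so $\Phi_\square$ is odd.

On the event \eqref{eq:shifted} we have $\pi_{\alpha_*}(V_R(x))\ge1$. By \eqref{eq:unique}, $|\Phi_\square(V_R(x))-\alpha_*|\le\sL\eps$ there. The complement has probability at most $\sL\eps$. On it we use the bound on $\Phi_\square$, and \eqref{eq:apriori} with Cauchy--Schwarz for $\alpha_*$. Since $\sA_{k_0}(\sigma\nabla u-J)(x)=2\alpha_*+O(\eps)$, we conclude that
\begin{equation}\label{eq:function}
\E^*\bigl|\sA_{k_0}(\sigma\nabla u-J)(x)-2\Phi_\square(V_R(x))\bigr|\le\sL\eps^{1/2}.
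\end{equation}

\emph{Step 4: the odd function averages to zero.} Apply Lemma~\ref{lem:average} to the components of $\Phi_\square$, with the radii $R$ and $\ell_2$. By part (i), the average of $\Phi_\square(V_R(x))$ over a cell of $\cD_1$ agrees with that of $\bar\Phi_\square(V_{\ell_2}(x))$, up to an error with negligible mean square. For interior cells the vector $V_R(x)-V_{\ell_2}(x)$ has a symmetric law, and for the other cells $\Phi_\square=0$. Thus $\bar\Phi_\square(0)=0$. We have $\log(\ell_2/R)\ge K$ and $\E|V_{\ell_2}(x)|\le\sL$. Part (ii) gives
\[
\E\bigl|\bar\Phi_\square(V_{\ell_2}(x))\bigr|\le\sL\eps^{-1/2}K^{-1/2}\le\eps^{1/2}.
\]
Together with \eqref{eq:function}, this proves Proposition~\ref{prop:ohm}.\qed

\section{Final combination of the main theorems}\label{sec:final}

We first identify the constant. By \eqref{eq:T}, \eqref{eq:poisson} and \eqref{eq:rough}, $\cS(Z_n)/\sqrt m$ converges in probability to $\kappa\int\sqrt\rho$. Taking $\rho=1$ and comparing with \eqref{eq:first} gives $\kappa=\kappa_1$.

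Even reflection turns $\cL$ into an operator with Lipschitz coefficients on a torus. The usual $W^{2,q}$ estimates therefore hold for $1<q<\infty$. For $\int f\,d\mu=0$, the solution of $\cL\psi=f\rho$ with $\int\psi\,d\mu=0$ satisfies
\begin{equation}\label{eq:elliptic}
\|\psi\|_{C^{1,1/2}}\le C\|f\|_\infty,\qquad \|\psi\|_\infty\le C\|f\|_{4/3}.
\end{equation}
In particular each $\varphi_k$ is $C^1$. By duality, the Green function of $\cL$ is bounded in $L^4$ in one variable, uniformly in the other.

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
Put $e_n=\sqrt m\,u_n-\kappa\cL^{-1}Z_n$, which has $\mu$-mean zero. Let $|f|\le2$ with $\int f\,d\mu=0$, and let $\psi$ be as in \eqref{eq:elliptic}. By \eqref{eq:T}, we have $\|u-u_n\|_\infty\le C/b$ and $\Lip(\psi\circ T-\psi)\le Cb^{-1/2}$. Using \eqref{eq:poisson} and \eqref{eq:J}, we obtain
\begin{align*}
\int e_nf\,d\mu&=\sqrt m\int u_nf\rho-\kappa\langle Z_n,\psi\rangle
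\approx\sqrt m\int\sqrt\rho\,\nabla u\cdot\nabla\psi-\kappa\langle\xi^0,\psi\rangle\\
&\approx\kappa\int(\sigma\nabla u-J)\cdot\nabla\psi
\approx\kappa\int\sA_1(\sigma\nabla u-J)\cdot\nabla\psi .
\end{align*}
The errors are bounded, uniformly in $f$, by a random variable with negligible mean. The last step uses the H\"older continuity of $\nabla\psi$. Taking the supremum over $f$ and applying Proposition~\ref{prop:ohm} gives
\[
\E\|e_n\|_1\le\sL m^{-1/100}.
\]
By \eqref{eq:rough} and $|u_n|\le\sqrt2$, we have $\E\|\sqrt m\,u_n\|_4^4\le\sL$. The bound on the Green function gives $\E\|\cL^{-1}Z_n\|_4^4\le C$. By H\"older's inequality,
\[
\E\|e_n\|_2^2\le\bigl(\E\|e_n\|_1\bigr)^{2/3}\bigl(\E\|e_n\|_4^4\bigr)^{1/3}\le\sL m^{-1/150}.
\]
Since $\sqrt{\log n}=2\sqrt{\pi m}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $l$ and put
\[
\Theta_l=\frac\kappa2\sum_{k\le l}\frac{\langle Z_n,\varphi_k\rangle^2}{\lambda_k},\qquad
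D=\sqrt m\,\cS(Z_n)-\Theta_l,\qquad
e=\sqrt m\,u_n-\kappa\sum_{k\le l}\frac{\langle Z_n,\varphi_k\rangle}{\lambda_k}\varphi_k .
\]
Replace one sample point $y$ by an independent copy $y'$, and let $D'$ be the new value of $D$. This subtracts $\alpha(\delta_y-\delta_{y'})$ from $Z_n$, where $|\alpha|\le n^{-1/2}$. The function $u_n$ is still an admissible test, and $\Theta_l$ is quadratic. Hence
\[
D-D'\le\alpha\bigl(e(y)-e(y')\bigr)+C_l/n .
\]
The Efron--Stein inequality bounds $\Var D$ by the sum of $\E(D-D')_+^2$ over all sample points. Therefore
\[
\Var D\le C\,\E\int e^2\,d(\mu_n+\mu_n'+\mu)+C_l/n .
\]
The Lipschitz constant of $e^2$ has $L^2(\PP)$ norm at most $C_lm$. By \eqref{eq:crude}, we can replace $\mu_n$ and $\mu_n'$ by $\mu$ with an error $o(1)$. Theorem~\ref{thm:potential} then gives
\begin{equation}\label{eq:L2}
\limsup_{n\to\infty}\Var\bigl(\sqrt m\,\cS(Z_n)-\Theta_l\bigr)\le C\sum_{k>l}\lambda_k^{-2},
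\end{equation}
with $C$ independent of $l$.

By the central limit theorem, $\Theta_l-\E\Theta_l$ converges in law to $\frac\kappa2\sum_{k\le l}(g_k^2-1)/\lambda_k$. The moments converge too, because the $\varphi_k$ are bounded. Let $l\to\infty$ in \eqref{eq:L2} and multiply by $2\sqrt\pi$. This proves \eqref{eq:law} and \eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
The density of the perturbed sample with respect to $\mu^{\otimes n}$ has second moment at most $\exp(\int\theta^2d\mu)$. By Cauchy--Schwarz and \eqref{eq:L2}, the variable $D$, centered at its unperturbed mean, tends to zero in $L^1$ under the perturbed law as $n\to\infty$ and then $l\to\infty$. Under that law, $(\langle Z_n,\varphi_k\rangle)_{k\le l}$ converges to $(g_k+\theta_k)_{k\le l}$. The conclusion follows as before.
\end{proof}

\section{Change of density, integrable fluxes, and measurability details}\label{sec:details}

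\subsection{The map $T$}\label{sec:flatten}
We use Moser's flow~\cite{Moser} in each cell of $\cD_1$. Translate the cell to $[0,\ell]^2$, where $\ell=1/b$. Put $f=\rho-\bar\rho$, and let $f_1(x_1)$ be the mean of $f(x_1,\cdot)$. The field
\[
v^0(x)=\Bigl(\int_0^{x_1}f_1(y)\,dy,\ \int_0^{x_2}\bigl(f(x_1,y)-f_1(x_1)\bigr)\,dy\Bigr)
\]
has divergence $f$ and Lipschitz constant $O(\ell)$. It is tangent to the boundary of the cell and vanishes at the corners. Hence $|v^0(x)^\perp\cdot(y-x)|\le C\ell|x-y|^2$ for boundary points $x,y$.

These are the hypotheses of Whitney's $C^{1,1}$ extension theorem~\cite[Chapter~VI]{Stein}. It gives a function $\psi$ with $\psi=0$ and $\nabla^\perp\psi=v^0$ on the boundary, and $\Lip\nabla\psi\le C\ell$. Then $v=v^0-\nabla^\perp\psi$ has divergence $f$ and vanishes on the boundary.

With $\rho_t=\rho-tf$ we have $\partial_t\rho_t+\dv v=0$. The velocity $v/\rho_t$ is $C\ell$-Lipschitz and vanishes on the boundary. Its time-one flow pushes $\rho$ to $\bar\rho$ and fixes the boundary of the cell. These maps fit together to give \eqref{eq:T}.

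\subs{}\subsection{Integrable fluxes}\label{sec:flux}
For $x,y\in Q$ and $\delta>0$, consider the broken line from $y$ to $x$ through a uniform point of $Q\cap B((x+y)/2,\delta)$. The average of the unit flows along these lines is an integrable field $J_{xy}$. It satisfies $\|J_{xy}\|_1\le|x-y|+2\delta$ and $\int J_{xy}\cdot\nabla v=v(x)-v(y)$ for every Lipschitz $v$. Integrating against an optimal coupling of the positive and negative parts of $\xi^0$, with $\delta$ small, gives \eqref{eq:J}.

\subsection{Measurability}
Optimal couplings and normalized optimal potentials form nonempty compact sets that depend measurably on the sample. They can therefore be selected measurably. The distance from a point to $\Gamma_\square$ is the infimum of a Borel function over the Polish space of quadruples $(J',u',z,p)$. It is universally measurable in the local configuration, which is enough on the completed probability space.

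\end{document}
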